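\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\wV}{\widehat V}
\newcommand{\wG}{\widetilde\Gamma}

\title[Square integrability of quantum Teichm\"uller space]{Quantum Teichm\"uller Space as a Square Integrable Representation of the Mapping Class Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the projective unitary representation of the mapping class group of a punctured surface given by quantum Teichm\"uller theory embeds in a multiple of the twisted regular representation, for every positive Planck constant and all real boundary lengths. In particular, it has no irreducible subrepresentation.
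\end{abstract}

\maketitle

\section{Introduction}

Quantum Teichm\"uller theory attaches to a punctured surface a Hilbert space with a projective unitary action of the mapping class group \cite{CF,Ka,FG}. The action is given by explicit products of quantum dilogarithms. Kashaev diagonalized the Dehn twists \cite{Ka2}, and Teschner studied the decomposition of the space under cutting along closed curves \cite{Te}. The shear coordinates act irreducibly \cite{Kim}. To our knowledge it has remained open whether the group does, and what kind of representation it carries. There is a prediction, going back to H.~Verlinde \cite{Ve} and developed in the physics of three-dimensional gravity \cite{CEZ}, that the Hilbert space consists of square integrable holomorphic sections of a line bundle over Teichm\"uller space. The mapping class group acts properly discontinuously there, so this would force the representation to lie in a multiple of the regular one.

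Here we prove that it does. The result holds in every genus, with any positive number of punctures, for all real boundary lengths and all $\hbar>0$, that is, for central charge at least $25$. It follows that there is no irreducible subrepresentation, that matrix coefficients vanish at infinity, and that every mapping class of infinite order has absolutely continuous spectrum. We do not construct the holomorphic model itself, and we do not treat closed surfaces.

The proof quantizes one inequality in McShane's identity \cite{Mc}. An ideal triangulation cuts a horocycle into segments, whose lengths are Penner's $h$-lengths \cite{Pe}. Their sum does not change under flips. Bowditch proved McShane's identity for the punctured torus from this invariance \cite{Bo}. Goncharov and Shen interpreted such sums as potentials and quantized them \cite{GS,GS2}, and Huang and Sun used the classical potentials to obtain identities in higher rank \cite{HS}. We realize the segments as positive quadratic forms and show that next to each simple loop there is a gap, bounded below by an injective operator. The forms do not commute with the boundary length, so all boundary lengths are treated together and separated at the end by a Fourier transform.

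Section \ref{tri} collects the topology of triangulations. Section \ref{dilog} proves an identity of quadratic forms for the quantum dilogarithm. Section \ref{qts} recalls the construction of the representation. Section \ref{horo} quantizes the horocycle and establishes the inequality. The main theorem and its consequences are in Section \ref{main}.

\section{Triangulations}\label{tri}

Let $S$ be a closed, connected, oriented surface of genus $g$ with $n\geq 1$ points removed, where $3g-3+n>0$. Let $\Gamma$ be the group of orientation preserving mapping classes that fix each puncture. Give $S$ a complete hyperbolic metric of finite area. An arc is a simple geodesic with both ends at punctures. A triangulation is a maximal set of disjoint arcs, called its edges. Self-folded triangles are allowed.

A lift of an edge $e$ to the universal cover is a diagonal of a quadrilateral. Label its vertices $P_1,\dots,P_4$ counterclockwise so that $e$ joins $P_1$ to $P_3$, and let $s_i$ be the edge under the side from $P_i$ to $P_{i+1}$. If $e$ borders two distinct triangles of $S$ it can be flipped, that is, replaced by the other diagonal $e'$. In that case no $s_i$ equals $e$.

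\begin{fact}[\cite{Har,Hat}; see also {\cite[Section 3]{FST}}]\label{ptolemy}
Any two triangulations are joined by flips. If both contain a given arc, the flips can be chosen to keep it. Closed paths of flips are generated by the elementary ones: a flip followed by its reverse, the square formed by flipping two edges with no common triangle, and the cycle of five triangulations of a pentagon.
\end{fact}

Fix a puncture $p$. Along any elementary closed path, some edge ending at $p$ is never flipped. Indeed, the sides of the quadrilaterals or the pentagon are not flipped, and each endpoint of a diagonal is an endpoint of a side.

Identify the universal cover with the upper half plane so that $\infty$ lies over $p$ and has stabilizer generated by $z\mapsto z+1$. A \emph{ray} is a real number $r$ such that the vertical geodesic from $\infty$ to $r$ covers an arc. It is a \emph{loop ray} if both ends of that arc are at $p$. The rays of the edges of a triangulation $\Delta$ form a discrete periodic set. The interval between two consecutive ones is a \emph{corner} of $\Delta$. It determines a triangle with a vertex at $\infty$, and so has a left side, a right side and an opposite side. A side of a triangle, oriented counterclockwise, is the left side at its initial vertex and the right side at its terminal vertex.

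A flip from $\Delta$ to $\Delta'$ changes corners in two ways. Wherever a lift of the quadrilateral has $P_1$ or $P_3$ at $\infty$, two consecutive corners $c_1<c_2$ of $\Delta$ merge into a corner $c$ of $\Delta'$. Wherever it has $P_2$ or $P_4$ at $\infty$, a corner $d$ of $\Delta$ splits into corners $d_1<d_2$ of $\Delta'$.

The lifts of mapping classes that fix $\infty$ form a central extension $\wG$ of $\Gamma$ by $\mathbb Z$. It acts on $\bR$ by increasing homeomorphisms that commute with $r\mapsto r+1$, and it preserves the sets of rays and loop rays.

\begin{proposition}\label{chain}
If $r<r'$ are rays, then $[r,r']$ is a finite concatenation of corners, each belonging to some triangulation.
\end{proposition}

\proof
We use arc surgery as in \cite{Hat}. Let $\sigma$ and $\sigma'$ be the arcs of $r$ and $r'$, and induct on the number of their crossings. If there are none, the arcs lie in one triangulation, whose corners fill $[r,r']$.

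Otherwise, descend from $\infty$ toward $r$ until first meeting a lift of $\sigma'$, and let $a<r<b$ be the endpoints of that lift. The vertical geodesic over $r'$ is another lift of $\sigma'$, so it does not cross this one, and $b\leq r'$. Turn at the meeting point and continue to $b$. This path projects to an embedded arc, so $b$ is a ray. The projected path can be pushed off $\sigma'$, and it can be pushed to cross $\sigma$ fewer times than $\sigma'$ does. Geodesics minimize crossings. Hence the induction hypothesis applies to $[r,b]$ and, if $b<r'$, to $[b,r']$.
\qed

\section{The Quantum Dilogarithm}\label{dilog}

Fix $\hbar>0$. For $|\mathrm{Im}\,z|<\pi(1+\hbar)$, Faddeev's quantum dilogarithm is
\[\Phi(z)=\exp\left(-\frac14\int_{\bR+i0}\frac{e^{-ikz}}{\sinh(\pi k)\sinh(\pi\hbar k)}\,\frac{dk}{k}\right).\]
Put $m_0(z)=e^{z^2/(4\pi i\hbar)}$.

\begin{fact}[\cite{FKV,FG}]\label{Phi}
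In this strip $\Phi$ is holomorphic and has no zeros. It satisfies
\[\overline{\Phi(z)}=\Phi(\bar z)^{-1},\qquad \Phi(x+\pi i\hbar)=(1+e^x)\,\Phi(x-\pi i\hbar)\quad(x\in\bR).\]
The product $\Phi(z)\Phi(-z)$ equals $m_0(z)$ times a constant of modulus one. As $\mathrm{Re}\,z\to-\infty$, $\Phi(z)\to1$ uniformly on closed substrips.
\end{fact}

For a positive self-adjoint operator $B$ write $B[\psi]=\|B^{1/2}\psi\|^2$, with the value $\infty$ off the domain of $B^{1/2}$. We write $B\leq B'$ if $B[\psi]\leq B'[\psi]$ for all $\psi$. Inversion of injective operators reverses this order. A finite sum of such forms is closed, so if it is finite on a dense set it is again the form of a positive self-adjoint operator. Commutation relations are always meant in the exponentiated form of Weyl.

It is well known that $\Phi$ conjugates one exponential into a sum of two \cite{Wo,FKV}. We need this as an equality of forms on every vector.

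\begin{proposition}\label{forms}
Let $x$ and $y$ be self-adjoint, and let $\psi$ be any vector.
\begin{enumerate}
\item If $[y,x]=2\pi i\hbar$, then $e^y[\Phi(x)\psi]=e^y[\psi]+e^{y+x}[\psi]$.
\item If $[y,x]=-2\pi i\hbar$, then $e^{y+x}[\Phi(x)\psi]+e^y[\Phi(x)\psi]=e^y[\psi]$.
\end{enumerate}
\end{proposition}

\proof
For (1) we may work with vector valued $L^2$ functions of $x$, with $y=2\pi i\hbar\,d/dx$. By the Paley--Wiener theorem the domain of $e^{y/2}$ is the Hardy space of the strip $0<\mathrm{Im}\,z<\pi\hbar$, and $e^{y/2}\psi$ is the boundary value $\psi^+(x)=\psi(x+\pi i\hbar)$. Bounded holomorphic functions multiply the Hardy space into itself. Let $N$ be the set of $\psi\in L^2$ such that $e^{-\epsilon x^2}\psi$ is in the Hardy space for all $\epsilon>0$. An element of $N$ still has a boundary value $\psi^+$.

Let $m$ be holomorphic near the closed strip, of modulus one on $\bR$, with $|m(z)|^{\pm1}\leq Ce^{C|z|}$ on the strip. We claim that $e^y[m\psi]=\infty$ for $\psi\notin N$, and that
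\begin{equation}\label{hardy}
e^y[m\psi]=\int|m(x+\pi i\hbar)|^2\,\|\psi^+(x)\|^2\,dx\qquad(\psi\in N).
\end{equation}
If $e^y[m\psi]$ is finite, then $\psi\in N$ because $e^{-\epsilon z^2}/m$ is bounded, and (\ref{hardy}) holds. Conversely, suppose that $\psi\in N$ and the integral is finite. Since $e^{-\epsilon z^2}m$ is bounded, $e^{-2\epsilon x^2}m\psi$ is in the Hardy space. Its two boundary values converge in $L^2$ as $\epsilon\to0$. As $e^{y/2}$ is closed, $e^y[m\psi]$ is finite. This proves the claim.

By Fact \ref{Phi} the claim applies to $m=1$, $m_0$ and $\Phi$. The corresponding weights in (\ref{hardy}) are $1$, $e^x$ and $1+e^x$. Since $m_0^{-1}ym_0=y+x$, we have $e^y[m_0\psi]=e^{y+x}[\psi]$, and (1) follows.

For (2), apply (1) with $y+x$, $-x$ and $\Phi(x)\psi$ in place of $y$, $x$ and $\psi$. The left side of (2) becomes
\[e^{y+x}[\Phi(-x)\Phi(x)\psi]=e^{y+x}[m_0(-x)\psi]=e^y[\psi].\]
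\qed

\section{Quantum Teichm\"uller Space}\label{qts}

We recall the construction of \cite{CF}; see also \cite{FG,Kim}. For a triangulation $\Delta$, let $V_\Delta$ be the real vector space with basis $x_e$ indexed by the edges. Regard an edge $f$ as the functional on $V_\Delta$ that reads the coefficient of $x_f$. The formula
\begin{equation}\label{eps}
\{x_e,\cdot\}=s_2+s_4-s_1-s_3
\end{equation}
defines a skew form. For each puncture $v$, let $\theta_v$ be the sum of $x_e$ over all ends of edges at $v$. The $\theta_v$ are a basis for the kernel of the form \cite{BL}.

Choose real numbers $t_v$, the boundary lengths. By the Stone--von Neumann theorem there is a unique irreducible representation $\cH_\Delta$ of $V_\Delta$ by self-adjoint operators with
\begin{equation}\label{ccr}
[w,w']=2\pi i\hbar\,\{w,w'\}
\end{equation}
in which each $\theta_v$ acts as $t_v$.

Suppose that flipping $e$ turns $\Delta$ into $\Delta'$. Define $\mu:V_{\Delta'}\to V_\Delta$ by
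\[\mu(x_{e'})=-x_e,\qquad \mu(x_f)=x_f+k_fx_e\quad(f\neq e'),\]
where $k_f$ is the number of $i\in\{2,4\}$ with $s_i=f$. This map preserves the form and the $\theta_v$. It is therefore implemented by a unitary $U_\mu:\cH_{\Delta'}\to\cH_\Delta$, unique up to a scalar. The operator of the flip is
\begin{equation}\label{K}
K=\Phi(x_e)^{-1}U_\mu.
\end{equation}

\begin{fact}[\cite{CF,FG}]\label{pent}
The product of the operators $K$ along a closed path of flips is a scalar.
\end{fact}

The substantial case is the pentagon, where this is the five term identity for $\Phi$ proved in \cite{FKV,Wo}. A mapping class $\gamma$ induces an isomorphism $V_\Delta\to V_{\gamma\Delta}$, and hence a unitary $\cH_\Delta\to\cH_{\gamma\Delta}$. Returning to $\cH_\Delta$ by flips gives a unitary $\pi(\gamma)$, defined up to a scalar. This projective representation $\pi$ of $\Gamma$ is the \emph{quantum Teichm\"uller representation}.

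\section{Quantized Horocycles}\label{horo}

Write $\theta=\theta_p$. Enlarge $V_\Delta$ to a space $\wV_\Delta$ by adding a generator $y_c$ for each corner $c$, subject to
\begin{equation}\label{rel}
y_{c_2}-y_{c_1}=x_e
\end{equation}
whenever $c_1<c_2$ meet at a ray of the edge $e$. The dimension goes up by one, and $y_{c+1}=y_c+\theta$. Classically, $e^{y_c}$ is the length of a horocycle inside the corner. Extend the skew form by requiring that, on $V_\Delta$,
\begin{equation}\label{yform}
\{y_c,\cdot\}=(\text{left side})+(\text{right side})-(\text{opposite side}).
\end{equation}
This is compatible with (\ref{eps}) and (\ref{rel}), since
\[(e+s_4-s_3)-(s_1+e-s_2)=s_2+s_4-s_1-s_3.\]
Counting ends of edges gives $\{y_c,\theta\}=2$ and $\{y_c,\theta_v\}=0$ for $v\neq p$. Let $\cK_\Delta$ be the irreducible representation (\ref{ccr}) of $\wV_\Delta$ in which $\theta_v=t_v$ for $v\neq p$.

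For a flip, extend $\mu$ in the notation of Section \ref{tri} by
\[\mu(y_c)=y_{c_1},\qquad \mu(y_{d_1})=y_d+x_e,\qquad \mu(y_{d_2})=y_d,\]
and by the identity on unchanged corners. Another way to say this is to compare the new and the old corner of the quadrilateral at one end of the side $s_i$:
\begin{itemize}
\item[$(*)$] For odd $i$, $\mu$ takes the new $y$ to the old $y$. For even $i$, it takes the new $y$ to the old $y$ plus $x_e$ at the initial end, and to the old $y$ minus $x_e$ at the terminal end.
\end{itemize}
By $(*)$ and $\mu(x_{e'})=-x_e$, the map $\mu$ respects (\ref{rel}).

It also preserves the form. Composition with $\mu$ takes the functional $e$ to $s_2+s_4-e'$ and fixes the other edges. At $P_1$ and $P_2$ it therefore takes the functionals of $y_{c_1}$, $y_d+x_e$ and $y_d$ to
\[s_1+s_4-e',\qquad s_2+e'-s_3,\qquad e'+s_1-s_4,\]
as (\ref{yform}) requires. The vertices $P_3$ and $P_4$ are symmetric to these, and the functionals of unchanged corners do not involve $e$. Thus (\ref{K}) defines a unitary $K:\cK_{\Delta'}\to\cK_\Delta$. Likewise each $\gamma\in\wG$ gives a unitary $\cK_\Delta\to\cK_{\gamma\Delta}$, up to a scalar.

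These operators intertwine $\theta$, and we need their fibers to vary continuously. Any $w\in\wV_\Delta$ with $\{w,\theta\}=2$ gives a model
\begin{equation}\label{model}
\cK_\Delta=L^2(\bR)\otimes\cH,\qquad \theta=t,\qquad w=4\pi i\hbar\,d/dt,
\end{equation}
where $\cH$ is an irreducible representation of $V_w=\{v\in V_\Delta\ |\ \{w,v\}=0\}$. As $V_\Delta=V_w\oplus\bR\theta$, the fiber over $t$ is $\cH_\Delta$ with $t_p=t$. Any other choice has the form $w+v+a\theta$ with $v\in V_w$. It is conjugate to $w$ by
\[t\mapsto\exp\left(\frac{tv+at^2/2}{4\pi i\hbar}\right),\]
so any two models differ by a strongly continuous family of unitaries. The operators induced by $\mu$ and $\gamma$ are constant families in suitable models, and $\Phi(x_e)$ is strongly continuous in any model. Hence all the operators above are given by strongly continuous families. For every $t$, their fibers are the operators of Section \ref{qts} with $t_p=t$.

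For rays $r<r'$ of $\Delta$, define
\[h^\Delta_{r,r'}[\psi]=\sum_{c\subset[r,r']}e^{y_c}[\psi].\]
These forms are all finite on one dense subspace, the Gaussians times polynomials in a Schr\"odinger model. Since $\{y_c,\theta\}=2$,
\begin{equation}\label{scale}
h^\Delta_{r,r'}[e^{is\theta}\psi]=e^{-4\pi\hbar s}\,h^\Delta_{r,r'}[\psi]\qquad(s\in\bR).
\end{equation}

\begin{proposition}\label{flip}
If $\Delta$ and $\Delta'$ differ by a flip and $r<r'$ are rays of both, then $h^{\Delta'}_{r,r'}[K^{-1}\psi]=h^\Delta_{r,r'}[\psi]$ for all $\psi\in\cK_\Delta$. The product of the operators $K$ along a closed path of flips is a scalar on $\cK_\Delta$.
\end{proposition}

\proof
For each corner $b$ of $\Delta'$ we have $e^{y_b}[K^{-1}\psi]=e^{\mu(y_b)}[\Phi(x_e)\psi]$. If $b$ is unchanged, then $y_b$ commutes with $x_e$ and its term is unchanged. At a merge $\{y_{c_1},x_e\}=1$, and Proposition \ref{forms}(1) shows that the new term is the sum of the two old ones. At a split $\{y_d,x_e\}=-1$, and Proposition \ref{forms}(2) shows that the two new terms add up to the old one.

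For the second statement it suffices to consider an elementary path. By Fact \ref{pent} the product is a function of $\theta$. Choose a ray $r$ that survives along the path, and let $W$ be the injective positive operator with form $h^\Delta_{r,r+1}$. By the first statement the product commutes with $W$. By (\ref{scale}), conjugation by $W^{ia}$ translates $\theta$ by $-4\pi\hbar a$. So the function is constant.
\qed

We now use the operators $K$ to identify all the $\cK_\Delta$ with one space $\cK$. It carries a projective representation $\Pi$ of $\wG$ that commutes with $\theta$. Conjugation by $\Pi(\gamma)$ takes the operator $y_c$ of $\Delta$ to the operator $y_{\gamma c}$ of $\gamma\Delta$. Let $\cD$ be the dense subspace on which all the forms $h^\Delta_{r,r'}$ are finite. By Proposition \ref{flip} it does not depend on $\Delta$.

Next we construct the gaps. Let $r$ be a loop ray, $\sigma$ its arc, and $\bar r$ the ray of $\sigma$ in $(r,r+1)$. Choose $\Delta$ containing $\sigma$, and let $a$ and $b$ be its first and last corners in $[r,\bar r]$. In $S$ they are the corners of one triangle at the two ends of the side $\sigma$. Put
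\[u=\tfrac12(y_a+y_b).\]
By (\ref{yform}), $\{u,\cdot\}=\sigma$ on $V_\Delta$. In particular $\{u,\theta\}=2$, and $V_u$ is spanned by the $x_f$ with $f\neq\sigma$. Modulo $V_u$ we have $x_\sigma\equiv\theta/2$. So (\ref{rel}) gives elements $v_c\in V_u$ with
\begin{equation}\label{split}
y_c=\begin{cases}u+v_c&\text{if }c\subset[r,\bar r],\\ u+\theta/2+v_c&\text{if }c\subset[\bar r,r+1],\end{cases}
\end{equation}
and $v_b=-v_a$. In the model (\ref{model}) with $w=u$, define positive operators $L$ and $L'$ on $\cH$ by
\[L[\xi]=\sum_{c\subset[r,\bar r]}e^{v_c}[\xi],\qquad L'[\xi]=\sum_{c\subset[\bar r,r+1]}e^{v_c}[\xi].\]
Then $L\geq e^{v_a}+e^{-v_a}\geq2$. The \emph{gap} at $r$ is the injective positive operator
\[G_r=e^u\otimes L^{-1}.\]

\begin{proposition}\label{gap}
The operators $u$, $1\otimes L$, $1\otimes L'$ and $G_r$ on $\cK$ depend only on $r$. Conjugation by $\Pi(\gamma)$ takes them to the corresponding operators for $\gamma r$. If $a$ is a corner of any triangulation with left endpoint $r$, then $G_r\leq e^{y_a}$.
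\end{proposition}

\proof
Consider a flip of an edge $e\neq\sigma$. By $(*)$, the map $\mu$ takes the new $u$ to the old one, which commutes with $x_e$. So the operator $u$ is unchanged, and with it the tensor decomposition (\ref{model}). For a Gaussian $f$, (\ref{split}) gives
\[h^\Delta_{r,\bar r}[f\otimes\xi]=e^u[f]\,L[\xi],\qquad h^\Delta_{\bar r,r+1}[f\otimes\xi]=e^{u+\theta/2}[f]\,L'[\xi].\]
By Proposition \ref{flip}, $L$ and $L'$ are unchanged as well. Fact \ref{ptolemy} now gives the first statement, and the second follows from it.

For the third, compute in a triangulation having $a$ as a corner. We have $e^{-v_a}=e^{v_b}\leq L$, so $L^{-1}\leq e^{v_a}$. Diagonalizing $u$ gives $e^u\otimes L^{-1}\leq e^u\otimes e^{v_a}=e^{y_a}$.
\qed

The next proposition is the quantum form of the statement that the gaps in a horocycle are disjoint.

\begin{proposition}\label{mcshane}
If $r'<r''$ are rays of a triangulation $\Delta$ and $\psi\in\cD$, then
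\[\sum_r G_r[\psi]\leq h^\Delta_{r',r''}[\psi],\]
where the sum is over all loop rays in $[r',r'')$.
\end{proposition}

\proof
On the rays of each triangulation there is a real function $z$, unique up to a constant, whose increment across each corner $c$ is $e^{y_c}[\psi]$. By Proposition \ref{flip}, the functions for two triangulations related by a flip can be made to agree on all common rays. Transporting $z$ in this way around an elementary closed path does not change it, since some ray survives along the path. By Fact \ref{ptolemy} the constants can therefore be chosen consistently with all flips. Two triangulations sharing a ray are joined by flips that keep it. So we obtain a single function $z$ on the set of all rays.

By Proposition \ref{chain}, $z$ is nondecreasing. If $r$ is a loop ray and $\rho>r$ is any ray, then $[r,\rho]$ begins with a corner $a$, and Proposition \ref{gap} gives
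\[z(\rho)-z(r)\geq e^{y_a}[\psi]\geq G_r[\psi].\]
Given loop rays $r_1<\dots<r_k$ in $[r',r'')$, apply this to consecutive terms of $r_1,\dots,r_k,r''$ and add. We get $\sum_jG_{r_j}[\psi]\leq z(r'')-z(r')=h^\Delta_{r',r''}[\psi]$.
\qed

\section{The Mapping Class Group and the Regular Representation}\label{main}

Let $\tau$ be a projective unitary representation of a countable group $H$ on a separable Hilbert space. Choose representatives, so that $\tau(\gamma)\tau(\gamma')=\omega(\gamma,\gamma')\tau(\gamma\gamma')$. The twisted regular representation acts on $\ell^2(H)$ by $\lambda(\gamma)\delta_{\gamma'}=\omega(\gamma,\gamma')\delta_{\gamma\gamma'}$. Call $\tau$ \emph{square integrable} if it is unitarily equivalent to a subrepresentation of a countable multiple of $\lambda$. Call a vector $\xi$ \emph{bounded} for $H$ if there is a constant $C$ with
\[\sum_{\gamma\in H}|\langle\psi,\tau(\gamma)\xi\rangle|^2\leq C\|\psi\|^2\quad\text{for all }\psi.\]
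Inner products are linear in the second variable. A bounded operator commuting with $\tau$ preserves the subspace of bounded vectors. The following criterion is standard.

\begin{proposition}\label{crit}
If $\tau$ is square integrable, its bounded vectors are dense. Conversely, if $\gamma\mapsto\langle\psi,\tau(\gamma)\xi\rangle$ is in $\ell^2(H)$ for all $\psi$ in one dense subspace and all $\xi$ in another, then $\tau$ is square integrable.
\end{proposition}

\proof
Finitely supported vectors in a multiple of $\lambda$ are bounded, and so are their projections to a subrepresentation. For the converse, choose a dense sequence $\xi_j$ in the second subspace. The operator $T_j\psi=\sum_\gamma\langle\tau(\gamma)\xi_j,\psi\rangle\delta_\gamma$, on its maximal domain, is closed and densely defined, and it intertwines $\tau$ with $\lambda$. The partial isometry $U_j$ in its polar decomposition is an intertwiner with the same kernel. These kernels intersect in $0$. So $\psi\mapsto(2^{-j}U_j\psi)_j$ is a bounded injective intertwiner, and its polar decomposition gives an isometric one.
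\qed

\begin{theorem}\label{thm}
Let $S$ have genus $g$ and $n\geq1$ punctures, with $3g-3+n>0$. For every $\hbar>0$ and all real boundary lengths, the quantum Teichm\"uller representation $\pi$ of $\Gamma$ is square integrable.
\end{theorem}

\proof
We use one estimate twice. Let $r$ be a loop ray and let $H\subset\wG$ fix $r$. Then $\Pi(H)$ commutes with $G_r$. Let $\eta$ be a vector in the domain of $G_r^{1/2}$ that is bounded for $H$, with constant $C$. For $\psi\in\cD$ and $\gamma_0\in\wG$,
\begin{align*}
\sum_{\gamma\in\gamma_0H}|\langle\psi,\Pi(\gamma)G_r^{1/2}\eta\rangle|^2
&=\sum_{\gamma\in H}|\langle G_r^{1/2}\Pi(\gamma_0)^{-1}\psi,\Pi(\gamma)\eta\rangle|^2\\
&\leq C\,G_{\gamma_0r}[\psi].
\end{align*}
Suppose that $\Lambda$ is a union of left cosets of $H$ that send $r$ to distinct points of $[r',r'')$, where $r'$ and $r''$ are rays of $\Delta$. Then Proposition \ref{mcshane} gives
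\begin{equation}\label{key}
\sum_{\gamma\in\Lambda}|\langle\psi,\Pi(\gamma)G_r^{1/2}\eta\rangle|^2\leq C\,h^\Delta_{r',r''}[\psi]\qquad(\psi\in\cD).
\end{equation}

First we treat the stabilizer of a loop ray. Choose a maximal system of disjoint arcs with both ends at $p$, and a triangulation $\Delta$ containing it. Let $r_0$ be one of the rays of this system, and let $r_1,\dots,r_k$ be its rays in $(r_0,r_0+1)$. Let $H_j\subset\wG$ be the subgroup fixing each of $r_0,\dots,r_j$. The system cuts $S$ into discs and once-punctured discs, so $H_k$ is trivial by the Alexander method \cite{FM}.

We show by descending induction that $\Pi|_{H_j}$ is square integrable. Assume this for $H_{j+1}$, and put $r=r_{j+1}$. Apply the spectral projections of $G_r$ for compact subsets of $(0,\infty)$ to the vectors bounded for $H_{j+1}$. The resulting vectors $\eta$ are again bounded. Since $G_r$ is injective, the vectors $G_r^{1/2}\eta$ span a dense subspace. The orbit $H_jr$ lies in $(r_0,r_0+1)$, so (\ref{key}) applies with $H=H_{j+1}$ and $\Lambda=H_j$. By Proposition \ref{crit}, $\Pi|_{H_j}$ is square integrable.

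Second, we choose test vectors. Use the model $\cK=L^2(\bR)\otimes\cH$ and the operators $u$, $L$, $L'$ attached to $r_0$. The group $H_0$ commutes with $u$ and $\theta$, so it acts on the factor $\cH$ alone. This action is a subrepresentation of $\Pi|_{H_0}$, so it is square integrable. It commutes with $L$ and $L'$, and hence with their form sum $Q\geq L\geq 2$. Let $D\subset\cH$ be the image under $Q^{-1/2}$ of the vectors bounded for $H_0$. This is a dense subspace.

Let $f(t)=e^{-t^2}$ and $\xi\in D$. Since $Q[\xi]$ is finite, (\ref{split}) and the relation $y_{c+1}=y_c+\theta$ show that $f\otimes\xi\in\cD$. The contraction $L^{1/2}Q^{-1/2}$ commutes with $H_0$, so $L^{1/2}\xi$ is bounded for $H_0$. Therefore
\[f\otimes\xi=G_{r_0}^{1/2}\eta,\qquad \eta=e^{-u/2}f\otimes L^{1/2}\xi,\]
with $\eta$ bounded for $H_0$. Thus $f\otimes\xi$ may be placed on either side of the inner product in (\ref{key}).

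Third, we pass to the whole group. Let
\[\Lambda=\{\gamma\in\wG\ |\ r_0-1<\gamma r_0<r_0+1\}.\]
This is a union of left cosets of $H_0$, and it maps onto $\Gamma$. It is closed under inversion, because elements of $\wG$ are increasing and commute with $r\mapsto r+1$. For $\xi,\xi'\in D$, $\gamma\in\Lambda$ and $s\in\bR$, put
\[F_\gamma(s)=\langle e^{is\theta}(f\otimes\xi'),\Pi(\gamma)(f\otimes\xi)\rangle.\]
By (\ref{key}) and (\ref{scale}),
\[\sum_{\gamma\in\Lambda}|F_\gamma(s)|^2\leq C_1e^{-4\pi\hbar s}.\]
Since $\Pi$ commutes with $\theta$, we also have
\[|F_\gamma(s)|=|\langle e^{-is\theta}(f\otimes\xi),\Pi(\gamma^{-1})(f\otimes\xi')\rangle|.\]
As $\Lambda=\Lambda^{-1}$, the same sum is at most $C_2e^{4\pi\hbar s}$. Together these give
\begin{equation}\label{decay}
\Big(\sum_{\gamma\in\Lambda}|F_\gamma(s)|^2\Big)^{1/2}\leq C_3\,e^{-2\pi\hbar|s|}.
\end{equation}

Finally, we fix the boundary length. Let $\Pi_t(\gamma)$ be the strongly continuous family of fibers of $\Pi(\gamma)$. Then
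\[F_\gamma(s)=\int e^{-ist}f(t)^2\,\langle\xi',\Pi_t(\gamma)\xi\rangle\,dt.\]
The function being transformed is continuous and integrable, and $F_\gamma$ is integrable by (\ref{decay}). So Fourier inversion holds at every $t$. By Minkowski's inequality,
\[f(t)^2\Big(\sum_{\gamma\in\Lambda}|\langle\xi',\Pi_t(\gamma)\xi\rangle|^2\Big)^{1/2}\leq\frac{C_3}{2\pi}\int e^{-2\pi\hbar|s|}\,ds<\infty.\]
At $t=t_p$ the operator $\Pi_t(\gamma)$ is, up to a scalar of modulus one, the value of $\pi$ on the image of $\gamma$ in $\Gamma$. Hence $\langle\xi',\pi(\cdot)\xi\rangle\in\ell^2(\Gamma)$ for all $\xi,\xi'\in D$, and Proposition \ref{crit} completes the proof.
\qed

\begin{corollary}
Under the hypotheses of Theorem \ref{thm}:
\begin{enumerate}
\item All matrix coefficients of $\pi$ vanish at infinity on $\Gamma$.
\item The restriction of $\pi$ to any infinite subgroup, including $\Gamma$ itself, has no irreducible subrepresentation.
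\item If $\gamma$ has infinite order, in particular if it is pseudo-Anosov, then $\pi(\gamma)$ has purely absolutely continuous spectrum.
\item The von Neumann algebra generated by $\pi(\Gamma)$ is finite. If every nontrivial conjugacy class of $\Gamma$ is infinite, it is isomorphic to the $\mathrm{II}_1$ factor $\lambda(\Gamma)''$.
\end{enumerate}
\end{corollary}

\proof
Statement (1) holds for multiples of $\lambda$. The restriction of $\lambda$ to a subgroup $H$ is a multiple of the twisted regular representation of $H$. For $H=\mathbb Z$ this is a bilateral shift, which gives (3). The algebra $\lambda(H)''$ has a faithful normal trace, so it is finite, and so is its image in any subrepresentation of a multiple of $\lambda$. When the nontrivial conjugacy classes are infinite it is a factor, and it maps isomorphically onto any nonzero image. This gives (4). It also shows that an irreducible subrepresentation of $\pi|_H$ would be finite dimensional, which contradicts (1) when $H$ is infinite.
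\qed

\end{document}
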